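# Minimal surfaces spanning curves near a great circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** *The number of embedded minimal surfaces spanning a smooth curve in $\mathbf S^3$ tends to infinity as the curve approaches a great circle. We deduce this from a sharp compactness theorem below area $6\pi$ and from Smith theory, which replaces the nondegeneracy usually needed to perturb a minimal surface.*

## 1. Introduction

A classical theorem of Hardt and Simon [HS] says that a compact embedded orientable minimal surface in $\mathbf S^3$ bounded by the great circle
$$C=\{(z,w)\in \mathbf S^3\subset\mathbf C^2: w=0\}$$
is a hemisphere. It is a central step in their boundary regularity theory for the oriented Plateau problem. Without orientability the picture is different. Lawson [L] found an embedded minimal Möbius band bounded by $C$, and recently Bernstein and Ketover [BK1] constructed embedded non-orientable examples of unbounded genus. Following them, we call a smooth compact embedded minimal surface with boundary $C$ a *filling*.

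Bernstein and Ketover asked how many minimal surfaces are bounded by a sufficiently small perturbation of $C$ [BK1, Question 7.11]. Their construction uses reflections across geodesics, which a general curve does not allow. Standard perturbation theory, as in [W1], requires control of the Jacobi fields. But every filling is degenerate, because it can be rotated about $C$, and for their high genus examples even the Morse index is an open question [BK2, Question C.2].

We show that the answer is larger than any prescribed number. The *genus* of a non-orientable surface is its number of cross-caps. The *Euler number* $e(\Sigma)$ of a surface $\Sigma\subset\mathbf S^3$ with connected boundary is the linking number of $\partial\Sigma$ with its push-off into $\Sigma$.

**Theorem 1.1 (Arbitrarily many solutions).** *For each integer $k\ge1$ there is $\varepsilon_k>0$ with the following property. Let $\Gamma\subset\mathbf S^3$ be a smooth closed curve and $g$ a smooth metric with*
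$$\|\Gamma-C\|_{C^4}+\|g-g_0\|_{C^3}<\varepsilon_k .$$
*Then $\Gamma$ bounds a compact, connected, embedded, non-orientable $g$-minimal surface of area less than $6\pi$ and genus at least $3^{k-1}$. Its Euler number is divisible by $3^{k-1}$ but not by $3^k$.*

*In particular, for every $N$, each curve sufficiently close to $C$ bounds $N$ embedded minimal surfaces of pairwise different genus.*

No symmetry or genericity is assumed of $\Gamma$ or $g$. To our knowledge, no lower bound tending to infinity was known. Our $\varepsilon_k$ depends on $k$, so the theorem does not decide whether a fixed perturbed curve bounds infinitely many minimal surfaces.

The first ingredient is a compactness theorem, valid in every codimension.

**Theorem 1.2 (Compactness below $6\pi$).** *Let $n\ge3$ and $\Lambda<6\pi$. The fillings in $\mathbf S^n$ of area at most $\Lambda$ are connected and form a compact set in the smooth topology.*

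The constant $6\pi$ is the area of three hemispheres, and it is sharp (Lemma 4.1). The area bound keeps the density below $2$, where blow-ups are flat. For closed surfaces this mechanism works below $8\pi$; see Kuwert–Li–Schätzle [KLS] and Bi–Zhou [BZ]. The threshold $6\pi$ was used for minimal Möbius bands in [BK3].

The second ingredient is topological.

**Theorem 1.3 (Smith; see [Br, III.7.9]).** *Let a finite $p$-group $G$ act on a pair $(X,Y)$ of compact subsets of a Euclidean space. If $\check H^*(X,Y;\mathbf Z_p)=0$, then $\check H^*(X^G,Y^G;\mathbf Z_p)=0$.*

The reference treats $G=\mathbf Z_p$, and the general case follows by induction on the order.

We minimize area among mod 2 chains invariant under a cyclic group of order $3^k$. Equivariant minimization of such chains was proposed in [BK1] for free actions. Among all surfaces, the minimizer may be unstable and very degenerate. However, Theorem 1.2 lets us reduce the problem to finite dimensions near the whole set of fillings with the same area. Theorem 1.3 then shows that no small perturbation can remove this set.

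The reduction is a form of the Moreau envelope, and the pairs to which we apply Theorem 1.3 are of Gromoll–Meyer type [GM]. Smith inequalities for local Floer homology have been used in Hamiltonian dynamics, for example in [SZ].

The argument also works in higher codimension.

**Theorem 1.4 (Odd-dimensional spheres).** *Let $n\ge3$ be odd and $N\ge1$. If a smooth closed curve $\Gamma\subset\mathbf S^n$ is sufficiently $C^4$-close to a great circle and a smooth metric $g$ is sufficiently $C^3$-close to $g_0$, then $\Gamma$ bounds $N$ compact connected embedded $g$-minimal surfaces. Their areas are pairwise different and less than $6\pi$.*

Section 2 contains the regularity theory and the proof of Theorem 1.2. In Section 3 we prove that symmetric minimizers persist and deduce Theorem 1.1. Section 4 treats higher codimension.

We use the following notation.

- $\mathbf S^n\subset\mathbf C\times\mathbf R^{n-1}$ is the unit sphere, with points $(z,w)$ and round metric $g_0$.
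- $C=\{w=0\}$, and $\rho(z,w)=(z,-w)$.
- $B_r(x)$ is a ball in $\mathbf R^{n+1}$.
- $\|V\|$, $\mathbf M(V)$ and $\Theta(V,x)$ are the weight, mass and density of a varifold $V$.
- $[V]$ is the mod 2 flat chain of an integral varifold $V$.
- $X^G$ is the fixed point set of a group $G$ acting on $X$.

## 2. Regularity below $6\pi$: the compactness theorem

We first recall what we need from geometric measure theory. A *geodesic net* is a finite union of geodesic arcs that meet only at their endpoints and carry positive integer multiplicities. The *valence* of a vertex is the sum of the multiplicities of the edges leaving it. A vertex is *balanced* if the unit vectors along these edges, counted with multiplicity, sum to zero.

**Theorem 2.1.**

1. *([A1], [A2], with Schauder estimates.) Let $V$ be an integral 2-varifold in $\mathbf S^n$, stationary in $\mathbf S^n\setminus C$, whose support contains $C$. Suppose that $\Theta(V,x)=1$ with $x\notin C$, or that $\Theta(V,x)=\frac12$ with $x\in C$. Then near $x$, $V$ is a smooth embedded minimal surface of multiplicity one, with boundary $C$ in the second case. If varifolds of the same kind converge to $V$, the convergence is smooth near $x$.*
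2. *([A1], [W2].) Let integral varifolds $V_i$ converge to $V$ in an open subset of Euclidean space, with locally bounded first variation and $\partial[V_i]=0$. Then $V$ is integral and $[V_i]\to[V]$.*
3. *([AA].) A stationary integral 1-varifold in a round sphere is a geodesic net.*

The equivariant minimizers are not known in advance to be smooth, so we work in a larger class.

**Definition 2.2.** Let $\mathcal V$ be the set of integral 2-varifolds $V$ in $\mathbf S^n$ such that

- $\delta V(X)=0$ for every smooth vector field $X$ on $\mathbf S^n$ that is tangent to $C$ along $C$;
- $\partial[V]=[C]$.

Every filling belongs to $\mathcal V$.

**Lemma 2.3 (Limits and tangent cones).** *A sequence in $\mathcal V$ of bounded mass has a subsequence converging to an element of $\mathcal V$.*

*If $V\in\mathcal V$ and $x\in\operatorname{spt}\|V\|$, then $V$ has a tangent cone at $x$ whose link is a geodesic net of length $2\pi\Theta(V,x)$. If $x\notin C$, all vertices are balanced and have even valence. If $x\in C$, the same holds except at the two unit tangent vectors $\pm v$ of $C$, which have odd valence.*

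*Proof.* We use Allard's reflection principle. For any vector field $X$, the field $X+\rho^*X$ is tangent to $C$ along $C$. Hence $W=V+\rho_\#V$ is stationary in all of $\mathbf S^n$. The monotonicity formula for $W$ gives
$$\|V\|(B_r(x))\le c\,\mathbf M(V)\,r^2\qquad\text{for all }x,\ r. \tag{2.1}$$
In particular, the $r$-neighborhood of $C$ has mass $O(r)$.

Let $V_i\in\mathcal V$ converge to $V$. The first variation condition passes to the limit. By (2.1), $\|V\|(C)=0$, so $V$ is integral by Theorem 2.1(2). A subsequence of $[V_i]$ converges to a chain $A$ with $\partial A=[C]$. By Theorem 2.1(2), $A=[V]$ away from $C$. By lower semicontinuity, $A$ has no mass on $C$. Thus $A=[V]$ and $V\in\mathcal V$.

Now let $T$ be a limit of rescalings of $V$ about $x$. If $x\notin C$, then $T$ is a stationary integral cone with $\partial[T]=0$, and the assertion follows from Theorem 2.1(3).

If $x\in C$, then $\Theta(V,x)=\frac12\Theta(W,x)$ exists. Since (2.1) is scale invariant, the preceding argument shows that $T$ is integral, is stationary away from the line $\ell=\mathbf Rv$, and satisfies $\partial[T]=[\ell]$.

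The varifold $T+\rho_\#T$ is a tangent cone of $W$. So the position vector is tangent to $T$ almost everywhere, and the usual argument [S1, §19] shows that $T$ is a cone. Its link lies in the link of $T+\rho_\#T$, which is a net. Away from $\pm v$ it is stationary, so it has constant multiplicity on edges and is balanced at vertices. The equation $\partial[T]=[\ell]$ gives the parity of the valences. ∎

**Lemma 2.4 (Low density implies flatness).** *Let $V\in\mathcal V$ and $x\in\operatorname{spt}\|V\|$.*

1. *If $x\notin C$ and $\Theta(V,x)<2$, then $\Theta(V,x)=1$.*
2. *If $x\in C$ and $\Theta(V,x)<\frac32$, then $\Theta(V,x)=\frac12$.*

*Proof.* Let $L$ be the net from Lemma 2.3.

(1) Along the ray through a vertex, the density of the cone is half the valence. By monotonicity it is less than $2$. Hence every valence equals $2$, and $L$ is a union of great circles. Since its length is less than $4\pi$, it is a single great circle.

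(2) By Crofton's formula, the length of $L$ is $\pi$ times the mean number of its intersections with great hyperspheres, counted with multiplicity. A generic hypersphere separates $v$ from $-v$, so it meets $L$ an odd number of times. The length is less than $3\pi$. Therefore some hypersphere meets $L$ exactly once, transversally, at a point $q$ that is not a vertex.

Let $L^+$ be the part of $L$ in the closed hemisphere containing $v$. After tilting this hemisphere slightly towards $q$, we see that $L^+$ lies in an open hemisphere. Central projection turns $L^+$ into a finite union of straight segments.

At a balanced vertex, some positive combination of the edge directions vanishes, and this remains true after projection. Such a vertex cannot be an extreme point of the convex hull. So the only extreme points are the images of $q$ and $v$, and $L^+$ lies in the arc from $q$ to $v$. Its multiplicity is one at $q$, and hence everywhere by balancing.

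The same holds on the other side. Thus $L$ is a half great circle, of length $\pi$. ∎

The next estimate uses the vector field from Simon's monotonicity formula [S2].

**Lemma 2.5 (Density bounds).** *Let $V\in\mathcal V$. Then*
$$\Theta(V,x)\le \frac{\mathbf M(V)}{4\pi}\qquad\text{for }x\in C .$$
*If, near $C$, $V$ is a smooth surface of multiplicity one with boundary $C$, then also*
$$\Theta(V,x)\le \frac{\mathbf M(V)}{4\pi}+\frac12\qquad\text{for }x\in\mathbf S^n\setminus C .$$

*Proof.* Let $Y$ be a vector field on $\mathbf R^{n+1}$ and $Y^\top$ its part tangent to $\mathbf S^n$. Then
$$\int\operatorname{div}_SY\,dV(y,S)=2\int Y\cdot y\,d\|V\|(y)+\delta V(Y^\top).$$
Take
$$Y_r(y)=\frac{y-x}{\max\{|y-x|,r\}^2}.$$
For almost every $r$ this is allowed, by smoothing the radial factor.

Inside $B_r(x)$ we have $\operatorname{div}_SY_r=2r^{-2}$ and $Y_r\cdot y\le\frac12$. Outside, $Y_r\cdot y=\frac12$. Since $y$ is orthogonal to $S$, outside we also have
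$$\operatorname{div}_SY_r=2|Y_r^{\perp S}|^2\ge\tfrac12 .$$
Letting $r\to0$ gives
$$2\pi\Theta(V,x)\le\tfrac12\mathbf M(V)+\limsup_{r\to0}\delta V(Y_r^\top). \tag{2.2}$$

If $x\in C$, then $Y_r^\top$ is tangent to $C$ along $C$, and the last term vanishes.

Let $x=(z,w)\notin C$. The last term is then $\int_C\nu\cdot(y-x)|y-x|^{-2}\,ds$, where $\nu\in\{0\}\times\mathbf R^{n-1}$ is the outward unit conormal. It is at most
$$\int_0^{2\pi}\frac{|w|\,d\varphi}{2-2|z|\cos\varphi}=\frac{\pi|w|}{\sqrt{1-|z|^2}}=\pi .$$
This proves the second bound. ∎

**Proposition 2.6 (Regularity).** *Every $V\in\mathcal V$ with $\mathbf M(V)<6\pi$ is a connected filling of multiplicity one.*

*Proof.* By Lemmas 2.5 and 2.4, the density is $\frac12$ at every point of $C$. Hence $V$ is smooth near $C$ by Theorem 2.1(1). The second bound of Lemma 2.5 now gives density less than $2$ at the other points of the support. So the density there is $1$, and $V$ is smooth everywhere.

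By (2.2), the component containing $C$ has area at least $2\pi$, and a closed component would have area at least $4\pi$. Hence there is no closed component. ∎

*Proof of Theorem 1.2.* Connectedness follows from Proposition 2.6. By Lemma 2.3, a sequence of fillings of area at most $\Lambda$ subconverges to some $V\in\mathcal V$ of mass at most $\Lambda$. By Proposition 2.6, $V$ is a filling of multiplicity one.

The supports converge in the Hausdorff sense, by monotonicity away from $C$. Theorem 2.1(1) then gives smooth convergence up to the boundary. ∎

## 3. Persistence of symmetric minimizers: the three-dimensional case

Let $\mathcal S$ be the space of smooth compact embedded surfaces in $\mathbf S^n$ with boundary $C$, with the $C^2$ topology. The surfaces near $\Sigma\in\mathcal S$ are the graphs
$$\Sigma_u=\{\exp_xu(x):x\in\Sigma\}$$
of $C^2$-small sections $u$ of the normal bundle that vanish on $C$.

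**Definition 3.1 (Persistence).** A family $\mathcal K$ of fillings is *persistent* if every neighborhood of $\mathcal K$ in $\mathcal S$ contains a $g$-minimal surface for all smooth metrics $g$ sufficiently $C^3$-close to $g_0$.

We begin with a finite-dimensional statement. The perturbation in it need not be invariant.

**Lemma 3.2.** *Let a finite $p$-group $G$ act orthogonally on a Euclidean space $E$. Let $F$ be a smooth invariant function on an invariant open set $U\subset E$, and let $c\in\mathbf R$. Assume that*

- *the set $Z=\{F=c,\ \nabla F=0\}$ is compact;*
- *$F\ge c$ on $U^G$, with equality at some point.*

*Then there are a compact set $K\subset U$ and $\delta>0$ such that every $F'\in C^2(U)$ with $|\nabla F'-\nabla F|<\delta$ on $K$ has a critical point in $K$.*

*Proof.* Choose an invariant $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ on an open neighborhood $O$ of $Z$. Put $K=\operatorname{spt}\chi$. By compactness there is $\kappa>0$ with
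$$|\nabla F|\ge\kappa\quad\text{on }(K\setminus O)\cap\{|F-c|\le\kappa\}.$$
By Sard's theorem we can choose $\tau\in(0,\kappa)$ such that $\tau|\nabla\chi|\le\kappa/2$ and $c\pm\tau$ are regular values of $F$. Define compact invariant sets
$$X=K\cap\{F\le c+\tau\chi\},\qquad Y=K\cap\{F\le c-\tau\chi\}.$$

At a point of $U^G$, the gradient of $F$ lies in $E^G$. So a point of $U^G$ with $F=c$, being a minimum of $F$ on $U^G$, belongs to $Z$. It follows that $X^G\neq\emptyset$. A point of $Y^G$ would have $F=c$ and $\chi=0$, which is impossible because $\chi=1$ on $Z$. Thus $Y^G=\emptyset$, and Theorem 1.3 gives
$$\check H^*(X,Y;\mathbf Z_p)\ne0. \tag{3.1}$$

Suppose that $F'$ has no critical point in $K$. Let $\phi_t$ be the flow of $-\chi\nabla F'$. It fixes the set $\{\chi=0\}$, on which $X$ and $Y$ coincide. On $\{\chi>0\}$ put $h=(F-c)/\chi$. There $X$ and $Y$ are the sets $\{h\le\tau\}$ and $\{h\le-\tau\}$, and along the flow
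$$\dot h=-(\nabla F-h\nabla\chi)\cdot\nabla F' .$$

Let $R=\{\chi>0,\ |h|\le\tau\}$. On $R\setminus O$ we have $(\nabla F-h\nabla\chi)\cdot\nabla F\ge\kappa^2/2$. On the compact set $K\cap\{F=c\pm\tau\}$, $|\nabla F|$ has a positive lower bound. Hence, for a small $\delta$ independent of $F'$,
$$\dot h\le-\kappa^2/4\ \text{ on }R\setminus O,\qquad \dot h<0\ \text{ on }O\cap\{h=\pm\tau\}.$$
In particular, $X$ and $Y$ are forward invariant.

The function $F'$ never increases along the flow. On $R\cap O$ it decreases at a rate at least $\min_K|\nabla F'|^2>0$, while $\dot h$ is bounded. So for a large constant $a$, the function $h+aF'$ decreases at a uniform rate throughout $R$. It is bounded on $R$. Therefore $\phi_T(X)\subset Y$ for some $T>0$.

The identity of $(X,Y)$ is thus homotopic, as a map of pairs, to a map into $(Y,Y)$. This contradicts (3.1). ∎

**Proposition 3.3 (Persistence without nondegeneracy).** *Let $G\subset O(n+1)$ be a finite $p$-group preserving $C$. Let $\mathcal K$ be a compact, $G$-invariant, relatively open subset of the set of fillings of area $c$. Assume that $\mathcal K$ contains a $G$-invariant surface, and that no $G$-invariant surface in $\mathcal S$ has area less than $c$. Then $\mathcal K$ is persistent.*

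*Proof.* **Step 1. A penalized area.**

Let $E$ be the space of restrictions to $\mathbf S^n$ of polynomials of degree at most $d$, with the $L^2$ inner product. The group $G$ acts orthogonally on $E$. For $\lambda>0$ define an equivariant map $\Psi:\mathcal S\to E$ by
$$\langle\Psi(\Sigma),f\rangle=\lambda\int_\Sigma f\,d\mu_{g_0}.$$
For a metric $g$ and $y\in E$, put
$$\mathcal E_{g,y}(\Sigma)=\operatorname{Area}_g(\Sigma)+\tfrac12|\Psi(\Sigma)-y|^2 .$$
We consider variations that fix $C$. If $\Psi(\Sigma)=y$, then $\Sigma$ is critical for $\mathcal E_{g,y}$ if and only if it is $g$-minimal.

Let $\Sigma\in\mathcal K$, $g=g_0$ and $y=\Psi(\Sigma)$. The second variation in a normal direction $u$ is
$$Q_\Sigma(u)+\lambda^2P_{\Sigma,d}(u),\qquad P_{\Sigma,d}(u)=\sum_j\Big(\int_\Sigma\nabla f_j\cdot u\Big)^2. \tag{3.2}$$
Here $Q_\Sigma$ is the index form of area and $(f_j)$ is an orthonormal basis of $E$. The form (3.2) is nondecreasing in $d$ and $\lambda$.

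We claim that for large $d$ and $\lambda$ it is positive definite on $W^{1,2}_0$ for all $\Sigma\in\mathcal K$. Otherwise there are $\Sigma_i\in\mathcal K$ and $u_i$ with $\|u_i\|_{L^2}=1$ and
$$Q_{\Sigma_i}(u_i)+i^2P_{\Sigma_i,i}(u_i)\le0 .$$
By compactness of $\mathcal K$, there is a uniform bound $Q_{\Sigma_i}(u)\ge\int|\nabla u|^2-b\int|u|^2$. Hence, along a subsequence, $\Sigma_i\to\Sigma$ and $u_i\to u\neq0$ in $L^2$, with $P_{\Sigma,d}(u)=0$ for every $d$.

By approximation, $\int_\Sigma\nabla f\cdot u=0$ for all smooth $f$. Every smooth normal section supported away from $C$ is the normal part of such a gradient. So $u=0$, a contradiction. We fix $d$ and $\lambda$ as in the claim.

**Step 2. Local solutions.**

Fix $\Sigma\in\mathcal K$ and $\alpha\in(0,1)$. For small $u$, the Euler–Lagrange equation of $\mathcal E_{g,y}$ at $\Sigma_u$ is a quasilinear elliptic system $\mathcal P(g,y,u)=0$. Its coefficients involve $g$, its first derivatives, and the polynomial $\Psi(\Sigma_u)-y$. Near $(g_0,\Psi(\Sigma),0)$, the map
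$$\mathcal P:C^3\times E\times C_0^{2,\alpha}\to C^{0,\alpha}$$
is $C^1$, where the subscript denotes zero boundary values. For $g=g_0$ it is smooth in $(y,u)$.

The derivative $D_u\mathcal P$ at this point is the operator of the form (3.2), namely the Jacobi operator plus an operator of finite rank. It is Fredholm of index zero and injective, hence invertible. The implicit function theorem gives a $C^1$ family of solutions $u(g,y)$, unique among sections small in $C^{2,\alpha}$. It is smooth in $y$ when $g=g_0$, and the solutions are smooth surfaces when $g$ is smooth.

Uniqueness also holds among $C^2$-small solutions. For such solutions, the coefficients of the system are bounded in $C^1$. Schauder estimates bound $u$ in $C^{2,\beta}$ for $\alpha<\beta<1$, and interpolation makes $u$ small in $C^{2,\alpha}$.

Let $\mathcal Z$ be the set of triples $(g,y,\Sigma')$ such that $g$ is smooth and $\Sigma'\in\mathcal S$ is critical for $\mathcal E_{g,y}$. We have shown that the projection $(g,y,\Sigma')\mapsto(g,y)$ is a local homeomorphism on $\mathcal Z$ near each point of the compact set
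$$\widehat{\mathcal K}=\{(g_0,\Psi(\Sigma),\Sigma):\Sigma\in\mathcal K\}.$$

**Step 3. Patching the local solutions.**

By Step 2, there is an open neighborhood of the diagonal in $\mathcal K\times\mathcal K$ on which $\Psi(\Sigma)=\Psi(\Sigma')$ implies $\Sigma=\Sigma'$. The remaining pairs form a compact set. Each of them is separated by the integral of some polynomial, so finitely many polynomials separate them all. After increasing $d$, which preserves Steps 1 and 2, we may assume that $\Psi$ is injective on $\mathcal K$.

A local homeomorphism into a Hausdorff space that is injective on a compact set is injective on a neighborhood of that set. We therefore obtain an open set $U\supset\Psi(\mathcal K)$ and a continuous family $\Sigma(g,y)$ of critical points of $\mathcal E_{g,y}$, defined for $y\in U$ and $g$ near $g_0$. It satisfies
$$\Sigma(g_0,\Psi(\Sigma))=\Sigma\qquad\text{for }\Sigma\in\mathcal K.$$
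After shrinking $U$, we may assume that $U$ is invariant and, by uniqueness, that $\Sigma(g_0,\gamma y)=\gamma\Sigma(g_0,y)$ for $\gamma\in G$.

Let $\mathcal U$ be a given neighborhood of $\mathcal K$. We may assume that it contains no filling of area $c$ outside $\mathcal K$. Shrinking the parameter set again, we arrange that all $\Sigma(g,y)$ lie in $\mathcal U$.

**Step 4. The reduced function.**

Put $F_g(y)=\mathcal E_{g,y}(\Sigma(g,y))$. Since $\Sigma(g,y)$ is critical,
$$\nabla F_g(y)=y-\Psi(\Sigma(g,y)).$$
Thus $F_g$ is $C^2$, and $\nabla F_g\to\nabla F_{g_0}$ locally uniformly as $g\to g_0$ in $C^3$. At a critical point $y$ of $F_g$, the surface $\Sigma(g,y)$ is $g$-minimal and has area $F_g(y)$.

The function $F=F_{g_0}$ is smooth and invariant. Its critical set at level $c$ is $\Psi(\mathcal K)$, which is compact. If $y\in U^G$, then $\Sigma(g_0,y)$ is invariant, so
$$F(y)\ge\operatorname{Area}(\Sigma(g_0,y))\ge c.$$
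Equality holds at the image under $\Psi$ of an invariant member of $\mathcal K$.

By Lemma 3.2, $F_g$ has a critical point for every $g$ near $g_0$. This gives a $g$-minimal surface in $\mathcal U$. ∎

**Remark 3.4.** Compactness is essential in this argument. The function $F(s,t)=t^2$ has a line of minima, but $t^2+\varepsilon s$ has no critical point. This is the reason we stay below $6\pi$.

We now construct the minimizers. Let $n$ be odd and identify $\mathbf R^{n-1}$ with $\mathbf C^{(n-1)/2}$. Let $G_k$ be the cyclic group of order $3^k$ generated by
$$\gamma_k(z,w)=\big(e^{2\pi i/3^k}z,\ e^{2\pi i/3}w\big).$$
Let $m_k$ be the infimum of the mass of $G_k$-invariant mod 2 flat chains in $\mathbf S^n$ with boundary $[C]$.

**Lemma 3.5 (Symmetric minimizers).** *We have $m_k<6\pi$, and $m_k$ is attained by a connected $G_k$-invariant filling $\Sigma_k$.*

*Proof.* Fix a unit vector $w_0\in\mathbf C^{(n-1)/2}$ and put $w_j=e^{2\pi ij/3}w_0$. Let $D_j$ be the hemisphere $\{(z,tw_j)\in\mathbf S^n:t\ge0\}$. The chain
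$$A_0=[D_0]+[D_1]+[D_2]$$
is invariant, has boundary $[C]$, and has mass $6\pi$.

The group acts freely on $C$. So we can choose a ball $B$ centered on $C$ whose translates are pairwise disjoint. Let $X$ be a vector field supported in $B$ that equals $\psi\,(0,w_1+w_2)$ along $C$, where $\psi\ge0$ and $\psi\not\equiv0$. The first variation of the area of $D_1\cup D_2$ along $X$ is
$$-\int_C\psi\,|w_1+w_2|^2\,ds<0 .$$
Hence the flow of $X$ carries the cycle $Z=[D_1]+[D_2]$ to a cycle $Z'$ of smaller mass that agrees with $Z$ outside $B$. Then
$$A_0+\sum_{\gamma\in G_k}\gamma_\#(Z+Z')$$
is invariant and has boundary $[C]$. In $\gamma B$ it equals $\gamma_\#([D_0]+Z')$, so its mass is less than $6\pi$.

By the compactness and rectifiability theorems for mod 2 chains [F], the infimum $m_k$ is attained by a rectifiable chain. Let $V$ be its varifold of multiplicity one.

The flow of an invariant vector field tangent to $C$ preserves the class of competitors, so $\delta V$ vanishes on such fields. Since $V$ is invariant, $\delta V(X)$ does not change when $X$ is averaged over $G_k$. Hence $V\in\mathcal V$, and Proposition 2.6 applies. ∎

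Let $(0,\eta_k(\varphi))$ be the inward unit conormal of $\Sigma_k$ at $(e^{i\varphi},0)$. Invariance gives
$$\eta_k(\varphi+2\pi/3^k)=e^{2\pi i/3}\,\eta_k(\varphi). \tag{3.3}$$

*Proof of Theorem 1.1.* Let $n=3$. The Euler number $e(\Sigma_k)$ is the degree of $\eta_k:\mathbf S^1\to\mathbf S^1$. By (3.3), there is an integer $j$ such that the argument of $\eta_k$ increases by $2\pi(\frac13+j)$ over each interval of length $2\pi/3^k$. Therefore
$$e(\Sigma_k)=3^{k-1}(1+3j).$$

An embedded surface bounded by an unknot has even Euler number. This number is zero if the surface is orientable, and otherwise its absolute value is at most twice the genus ([M]; see also [BK1, §5]). Hence $\Sigma_k$ is non-orientable and has genus at least $3^{k-1}$.

Let $\mathcal K$ be the set of fillings that have area $m_k$, are diffeomorphic to $\Sigma_k$, and have the same Euler number as $\Sigma_k$. The last two conditions are open and closed in $\mathcal S$, and they are preserved by $G_k\subset SO(4)$. Since $m_k<6\pi$, Theorem 1.2 shows that $\mathcal K$ is compact. By Lemma 3.5 and Proposition 3.3, $\mathcal K$ is persistent.

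Choose a neighborhood $\mathcal U$ of $\mathcal K$ whose members have the same diffeomorphism type and Euler number as $\Sigma_k$, and have area less than $(m_k+6\pi)/2$.

If $\Gamma$ is $C^4$-close to $C$, there is a smooth diffeomorphism $\Phi$ of $\mathbf S^3$ that is $C^4$-close to the identity and maps $C$ to $\Gamma$. For $\varepsilon_k$ small, $\Phi^*g$ is as $C^3$-close to $g_0$ as we wish. So there is a $\Phi^*g$-minimal surface $\Sigma\in\mathcal U$, and its $\Phi^*g$-area is less than $6\pi$. The surface $\Phi(\Sigma)$ has the required properties.

Finally, the genus of $\Sigma_k$ tends to infinity. Choose $N$ values of $k$ for which these genera are different, and take the smallest of the corresponding $\varepsilon_k$. This proves the last assertion. ∎

Bernstein and Ketover also ask for the least area of a filling of given genus and Euler number [BK1, Question 7.3]. We obtain the following asymptotic information.

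**Corollary 3.6.** *Let $a_j$ be the infimum of the areas of non-orientable fillings of genus $j$ in $\mathbf S^3$, with $a_j=\infty$ if there is none. Then $\liminf_{j\to\infty}a_j=6\pi$.*

*Proof.* By Theorem 1.2, only finitely many genera occur below any area $\Lambda<6\pi$. The surfaces $\Sigma_k$ have unbounded genus and area less than $6\pi$. ∎

## 4. Higher codimension

For $n>3$ the conormal has no winding number, so we distinguish the surfaces by their areas.

**Lemma 4.1 (Sharpness of $6\pi$).** *For every odd $n\ge3$, no subsequence of $\Sigma_k$ converges smoothly, and $m_k\to6\pi$.*

*Proof.* Along a smoothly convergent subsequence, the conormals $\eta_k$ would converge uniformly to a continuous unit vector field $\eta$. By (3.3) we would have $\eta=e^{2\pi i/3}\eta$, which is impossible.

By Theorem 1.2, no subsequence of $m_k$ stays below a number $\Lambda<6\pi$. Since $m_k<6\pi$, the limit is $6\pi$. ∎

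Because $\mathbf S^3\subset\mathbf S^n$ is totally geodesic, Theorem 1.2 fails at $\Lambda=6\pi$ for every $n\ge3$.

*Proof of Theorem 1.4.* By Lemmas 3.5 and 4.1, there are $k_1,\dots,k_N$ with
$$m_{k_1}<\dots<m_{k_N}<6\pi .$$
Choose pairwise disjoint closed intervals $I_j\subset(0,6\pi)$ that contain the $m_{k_j}$ in their interiors.

Let $\mathcal K_j$ be the set of all fillings of area $m_{k_j}$. By Theorem 1.2 it is compact and consists of connected surfaces. By Lemma 3.5 and Proposition 3.3, applied with $G=G_{k_j}$, it is persistent.

Pull back $g$ by a diffeomorphism close to the identity that maps $C$ to $\Gamma$, as in the proof of Theorem 1.1. For $\Gamma$ and $g$ close enough to $C$ and $g_0$, we obtain for each $j$ a connected embedded $g$-minimal surface with boundary $\Gamma$ and area in $I_j$. ∎

**Remark 4.2.** If $n$ is even, a group of odd order preserving $C$ fixes a unit vector of $\mathbf R^{n-1}$. It then preserves a hemisphere, and equivariant minimization gives nothing new. Theorem 1.2 and Proposition 3.3 still hold in this case, but we do not obtain Theorem 1.4.
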